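\documentclass[a4paper,11pt]{article}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathbf B}
\newcommand{\N}{\mathbf N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Area}{\operatorname{Area}}

\title{The Dirichlet Willmore flow in arbitrary genus:\\
Optimal energy threshold and finite-time singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an energy threshold, optimal in every genus, below which the Willmore flow with clamped boundary exists for all times with bounded curvature. This extends a theorem of Blatt and Schlierf from genus zero to arbitrary genus and removes one of its two energy conditions. Below the threshold, the flow converges smoothly or subconverges to a noncompact Willmore surface which keeps the whole boundary and all handles. Arbitrarily close above it, we find annuli whose flow becomes singular in finite time. The same method yields finite-time singularities of the Willmore flow of closed tori, with energy arbitrarily close to $8\pi$.
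\end{abstract}

\section{Introduction and main results}

For a smooth immersion $f\colon\Sigma\to\R^3$ of an oriented surface, we denote the area measure by $\mu$, the unit normal by $n$, and the second fundamental form and its traceless part by $A$ and $A^0$. The mean curvature is $H=\operatorname{tr}A$, so that $\Delta f=Hn$. The Willmore energy and its $L^2$-gradient are
\[
\W(f)=\frac14\int_\Sigma H^2\dd\mu\quad\text{and}\quad\nabla\W(f)=\frac12\big(\Delta H+|A^0|^2H\big)n,
\]
and $f$ is a \emph{Willmore immersion} if $\nabla\W(f)=0$. The infimum $\beta_k$ of $\W$ among closed oriented surfaces of genus $k$ is attained by an embedding, and
\begin{equation}\label{eq:beta}
\beta_0=4\pi,\qquad 2\pi^2\le\beta_k<8\pi,\qquad\beta_{h+k}<\beta_h+\beta_k-4\pi\qquad\text{for $h,k\ge1$},
\end{equation}
see \cite{LY,Kus,Sim,BK,MN}.

The gradient flow of $\W$ exists globally and converges for spheres \cite{KS04} and for tori of revolution \cite{DMSS} of energy at most $8\pi$. Above $8\pi$ it need not converge \cite{Bla09,DMSS}, but these examples leave open whether the existence time is finite. Finite-time singularities were suggested by the numerical experiments in \cite{MS}. They are known when area or volume terms are added to the energy \cite{MW,Bla18}. For the Willmore flow itself, their existence is recorded as an open problem in \cite{MBS}.

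From now on, unless it is said to be closed, $\Sigma$ is compact, connected and oriented, of genus $g$, and $\partial\Sigma\ne\emptyset$. We fix a compact one-dimensional submanifold $\Gamma\subset\R^3$, a diffeomorphism $\gamma\colon\partial\Sigma\to\Gamma$ and a smooth unit normal field $\N$ along $\Gamma$. The outer unit conormal is denoted by $\eta$. For the stationary problem with clamped boundary we refer to \cite{Pal,Sch10,Dal,NP,Poz}.

\subsection{The Dirichlet Willmore flow: main results}

Let $f\colon[0,T)\times\Sigma\to\R^3$ be the maximal smooth solution of
\begin{equation}\label{eq:flow}
\partial_tf=-\nabla\W(f),\qquad f(0)=f_0,\qquad f=\gamma\ \text{ and }\ \partial_\eta f=\N\circ\gamma\ \text{ on $\partial\Sigma$}.
\end{equation}
Initial data are smooth and satisfy the compatibility conditions, which is automatic if they are flat near $\partial\Sigma$. Along the flow, $\frac{\mathrm d}{\mathrm dt}\W(f)=-\|\nabla\W(f)\|_{L^2}^2$. Put
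\[
\B(x_0)=\int_\Gamma\frac{\langle\N(p),p-x_0\rangle}{|p-x_0|^2}\dd\mathcal H^1(p)\quad\text{for $x_0\in\R^3$}.
\]
Following work on cylinders of revolution \cite{Sch24,Sch25,Eic}, Blatt and Schlierf \cite[Theorem~1.1]{BS} proved global existence and a uniform curvature bound provided that
\begin{equation}\label{eq:old}
g=0\quad\text{and}\quad\W(f_0)\le\min\Big\{8\pi-2\sup_{\R^3}\B,\ 4\pi-2\sup_\Gamma\B\Big\}.
\end{equation}

We show that the second term in \eqref{eq:old} can be dropped, and that higher genus only requires a condition of Douglas type. Let $m_h=m_h(\Gamma,\N)$ be the infimum of $\W$ among compact connected oriented immersed surfaces of genus $h$ whose boundary is mapped diffeomorphically onto $\Gamma$ with outer conormal $\N$. Define
\begin{equation}\label{eq:Lambda}
\Lambda_g(\Gamma,\N)=\min\Big\{8\pi-2\sup_{\R^3}\B,\ \min_{0\le h<g}\big(m_h+\beta_{g-h}-4\pi\big)\Big\},
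\end{equation}
where the second term is omitted if $g=0$. Pointed convergence and the density at infinity $\theta^2(\cdot,\infty)$ are recalled in Appendix~\ref{app}.

\begin{theorem}\label{thm:main}
Let $g\ge0$ be arbitrary and $\W(f_0)\le\Lambda_g(\Gamma,\N)$. Then $T=\infty$ and $\sup_{t\ge0}\|A_{f(t)}\|_{L^\infty}<\infty$, and exactly one of the following holds.
\begin{enumerate}
\item[(a)] There are $t_j\nearrow\infty$ and $p\in\partial\Sigma$ such that $(f(t_j),p)$ converges to a proper Willmore immersion $\hat f\colon\hat\Sigma\to\R^3$ with bounded curvature, where $\hat\Sigma$ is diffeomorphic to $\Sigma$ with one interior point removed. The boundary $\partial\hat\Sigma$ is mapped diffeomorphically onto all of $\Gamma$ with conormal $\N$, and
\[
\theta^2(\hat f,\infty)=1,\qquad\W(\hat f)+4\pi\le\lim_{t\to\infty}\W(f(t))<\W(f_0).
\]
\item[(b)] After reparametrization, $f(t)$ converges smoothly as $t\to\infty$ to a Willmore immersion of $\Sigma$ with boundary $\Gamma$ and conormal $\N$.
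\end{enumerate}
\end{theorem}

In \cite{BS}, the limit in (a) was allowed to lose boundary components, and the number of its ends was not determined. The threshold has the following explicit lower bound.

\begin{corollary}\label{cor:explicit}
The conclusions of Theorem~\ref{thm:main} hold if
\[
\W(f_0)+2\sup_{\R^3}\B\le\begin{cases}8\pi&\text{for $g=0$},\\2\pi^2&\text{for $g\ge1$}.\end{cases}
\]
If also $\W(f_0)\le4\pi$, then (b) holds, so the stationary Dirichlet problem has a smooth solution of genus $g$.
\end{corollary}
\begin{proof}
Formula \eqref{eq:mono} at an interior point of a competitor gives $m_h\ge4\pi-2\sup\B$. Now use \eqref{eq:beta}. Case (a) requires $\W(f_0)>4\pi$.
\end{proof}

For the unit circle with $\N(x)=x$, the genus-zero threshold rises from $2\pi$ in \eqref{eq:old} to $4\pi$. For $\N(x)=-x$ it rises from $6\pi$ to $8\pi$.

\begin{remark}
In every genus $g\ge1$ there are data with $\W(f_0)<\Lambda_g$. Let $f_0$ parametrize $S\setminus U$, where $S$ is a closed minimizer of genus $g$ and $U\subset S$ is a disk which is not totally umbilic. Comparing \eqref{eq:mono} for $f_0$ and $S$ gives $\W(f_0)+2\sup\B\le\beta_g<8\pi$. Attaching $U$ to a competitor gives $m_h\ge\beta_h-\W(U)$. For $h=0$, Gauss--Bonnet improves this bound by $\frac12\int_U|A^0|^2\dd\mu>0$. The claim now follows from \eqref{eq:beta}.
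\end{remark}

In no genus can $\Lambda_g$ be replaced by $\Lambda_g+\varepsilon$.

\begin{theorem}[Optimality]\label{thm:opt}
Let $\varepsilon>0$.
\begin{enumerate}
\item[(i)] There are boundary data with $\Lambda_0(\Gamma,\N)\ge0$ and an annulus $f_0$ with $\W(f_0)<\varepsilon$ for which $T<\infty$.
\item[(ii)] Let $g\ge1$, let $\Gamma$ be the unit circle in $\R^2\times\{0\}$ and $\N(x)=x$. Then $\Lambda_g=\beta_g-4\pi<4\pi$, and there are initial data of genus $g$ with $\W(f_0)<\Lambda_g+\varepsilon$. Every solution of genus $g$ with $\W(f_0)<4\pi$ satisfies $\sup_{t<T}\|A_{f(t)}\|_{L^\infty}=\infty$.
\end{enumerate}
\end{theorem}

Nonconvergent cylinders of revolution, with two coinciding boundary circles, were found in \cite[Theorem~1.2]{Sch24}, without deciding whether $T<\infty$. The argument for (i) also applies without boundary.

\begin{theorem}[Finite-time singularities of closed surfaces]\label{thm:closed}
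Let $f_0$ be a torus of revolution whose profile curve $(r,z)\colon\R/2\mathbb Z\to(0,\infty)\times\R$ has turning number zero, with $r$ even and $z$ odd. If $\W(f_0)<9\pi$, then the Willmore flow starting at $f_0$ has a finite maximal existence time. There are such tori with energy arbitrarily close to $8\pi$.
\end{theorem}

Figure-eight profiles were used in \cite{MuS} and \cite[Theorem~1.4]{DMSS} to show nonconvergence. To our knowledge, Theorems~\ref{thm:opt}(i) and~\ref{thm:closed} give the first finite-time singularities of the Willmore flow. Two questions are not settled here: whether $T$ can be finite in Theorem~\ref{thm:opt}(ii), and whether the limit in Theorem~\ref{thm:main}(a) is independent of the sequence $t_j$.

\subsection{Proof strategy: Rigidity, cutting along an end, and gradient bounds}

We start from the blow-up analysis of \cite{BS}. Write
\[
\W_\infty(f)=\W(f)+4\pi\theta^2(f,\infty).
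\]
We call a proper Willmore immersion of a connected oriented surface \emph{regular at infinity} if it has finite energy and quadratic area growth, and if $|f|^{k+1}|\nabla^kA|\to0$ as $|f|\to\infty$ for all $k\ge0$. Boundary blow-ups are excluded by the following result, which has no assumption on the genus.

\begin{proposition}[Rigidity of boundary blow-ups]\label{prop:rigid}
Let $f\colon\hat\Sigma\to\R^3$ be regular at infinity, and let it map $\partial\hat\Sigma$ diffeomorphically onto $\R e_1$ with $\partial_\eta f=-e_2$. If $\W_\infty(f)<6\pi$, then $f$ is a diffeomorphism onto a half-plane.
\end{proposition}

In \cite[Proposition~1.6]{BS} this is shown for genus zero and $\theta^2(f,\infty)<1$, by reflection and Bryant's classification. We use instead that the surface is minimal in hyperbolic space, and combine the maximum principle with a flux identity. The hyperbolic minimality of Willmore surfaces containing an umbilic geodesic is known, see \cite[Theorem~1.3]{MM} and the references there.

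Interior blow-ups and noncompact limits have a single planar end. Cutting along it, in the spirit of \cite{Sim,BK}, leads to the second term in \eqref{eq:Lambda}.

For the finite-time results we bound $\|\nabla\W\|_{L^2}$ from below on a class of surfaces preserved by the flow. Such a bound can only degenerate along a shrinking neck. A neck of radius $r_0$ transmits a force of size at most $C/|\log r_0|$, whereas our surfaces would need a force bounded away from zero to be in equilibrium.

\subsection{Structure of the article}

Section~\ref{sec:rigid} proves Proposition~\ref{prop:rigid}. Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:opt}(ii). Section~\ref{sec:finite}, which is independent of these sections, treats the finite-time singularities. Appendix~\ref{app} states the results that we quote from \cite{BS}.

\section{Rigidity of boundary blow-ups}\label{sec:rigid}

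\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
Write $f=(x,y,z)$ and choose the orientation with $n=e_3$ on $\partial\hat\Sigma$. Since $n$ is constant along the boundary, we have $H=A(\eta,\eta)$ and $\partial_\eta n=He_2$ there. Let $\mathcal L=\Delta+|A^0|^2$ and $Y=Hf+2n$. From $\Delta f=Hn$ and $\Delta n=-|A|^2n-\nabla H$ we get $\mathcal LY=(\mathcal LH)f=0$.

\emph{Step 1: Flux identities.} The vector fields
\[
X_i=Y_i\nabla H-H\nabla Y_i=2n_i\nabla H-H^2\nabla f_i-2H\nabla n_i
\]
are divergence free and of size $o(|f|^{-2})$ at infinity. By the coarea formula, there are regular values $R_j\to\infty$ of $|f|$ whose level sets have length at most $CR_j$. On the boundary, $\langle X_2,\eta\rangle=-H^2$ and $\langle X_3,\eta\rangle=2\partial_\eta H$. The divergence theorem on $\{|f|\le R_j\}$ therefore gives
\begin{equation}\label{eq:flux}
H=0\text{ on $\partial\hat\Sigma$}\qquad\text{and}\qquad\lim_{j\to\infty}\int_{-R_j}^{R_j}\partial_\eta H\dd x=0.
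\end{equation}
The first identity also appears in \cite{BS}, following \cite{Pal,Dal}. On the boundary we now have $Y_2=0$ and $\partial_\eta Y_2=H=0$. Unique continuation from Cauchy data \cite{Aro} yields
\begin{equation}\label{eq:hyp}
Y_2=yH+2n_2=0\quad\text{on $\hat\Sigma$}.
\end{equation}

\emph{Step 2: The components of $\{y\ne0\}$.} By \eqref{eq:hyp}, $|\nabla y|=1$ on $\{y=0\}$. Hence this set consists of $\partial\hat\Sigma$ and of smooth interior curves across which $y$ changes sign. The closure $M$ of any component of $\{y\neq0\}$ is a properly immersed surface with nonempty boundary in the plane $\{y=0\}$ and conormal $\pm e_2$. If $x_0\in f(\partial M)$, the boundary integrand in \eqref{eq:mono} for $f|_M$ vanishes, and so $\W_\infty(f|_M)\ge2\pi$.

Since $\W_\infty(f)<6\pi$, there are at most two components. One closure $M_+\subset\{y\ge0\}$ contains $\partial\hat\Sigma$. The other one, if present, is a set $M_-\subset\{y\le0\}$ containing all interior curves of $\{y=0\}$.

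We claim that $f(M_-)$ avoids the half-plane $P=\{y\le0,\ z=0\}$. Suppose that $x_0\in P\cap f(M_-)$. If $x_0\notin\R e_1$, then $\theta^2(f,x_0)\ge1$, and the boundary integral in \eqref{eq:mono} for $f$ equals $-\pi$. If $x_0\in\R e_1$, then $\theta^2(f,x_0)\ge\frac32$, and that integral vanishes. Both cases give $\W_\infty(f)\ge6\pi$, which proves the claim. As $M_-$ is connected, we may assume after a reflection that $z>0$ on $M_-$. Thus $z\ge0$ on $\partial M_+$, whether or not $M_-$ is present.

\emph{Step 3: Maximum principle.} For $t>0$ put $v=|f+te_3|^2$. Then
\[
y\Delta v-2\langle\nabla y,\nabla v\rangle=2Y_2\langle f+te_3,n\rangle=0.
\]
By properness, $v$ attains its minimum on $M_+$. By the strong maximum principle it does so on $\partial M_+$, where $v\ge t^2$. Hence $|f|^2+2tz\ge0$ on $M_+$, and $t\to\infty$ gives $z\ge0$ on $M_+$.

Near $\partial\hat\Sigma$, the surface is therefore a graph $z=u(x,y)\ge0$ over $\{y\ge0\}$. By \eqref{eq:flux}, $u=u_y=u_{yy}=0$ at $y=0$, and so $-\partial_\eta H=u_{yyy}\ge0$ there. The second identity in \eqref{eq:flux} forces $\partial_\eta H=0$, and unique continuation gives $H\equiv0$. Then $z$ is harmonic with zero Cauchy data, so $z\equiv0$ and $M_-$ is absent. Thus $f$ is a covering of the half-plane $\{y\ge0,\ z=0\}$, and hence a diffeomorphism.
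\end{proof}

For the unit circle with $\N(x)=x$, the divergence theorem on the unit disk shows that
\begin{equation}\label{eq:circle}
\sup_{\R^3}\B=2\pi\quad\text{and}\quad\B=\pi\text{ on $\Gamma$}.
\end{equation}
For these data, uniqueness among disks is proved in \cite{Pal,Dal}, and nonexistence of minimizers of positive genus in \cite{Poz}. We need the following statement on critical points.

\begin{corollary}\label{cor:circle}
Let $f\colon\Sigma\to\R^3$ be a Willmore immersion with these boundary data and $\W(f)<4\pi$. Then $\Sigma$ is a disk.
\end{corollary}
\begin{proof}
Fix $q\in\Gamma$. By \eqref{eq:mono} and \eqref{eq:circle}, $\theta^2(f,q)<\frac32$, so $q$ has exactly one preimage $p$. Consider $\tilde f=(f-q)/|f-q|^2$ on $\Sigma\setminus\{p\}$. This is a proper Willmore immersion bounded by a line. Its conormal is constant, because the inversion maps the flat disk to a half-plane. Smoothness of $f$ at $p$ gives $\theta^2(\tilde f,\infty)=\frac12$ and $|\nabla^kA_{\tilde f}|=O(|\tilde f|^{-k-2})$. The transformation rule for $H$ and \eqref{eq:mono} give $\W(\tilde f)=\mathcal J(f,q)=\W(f)$. Hence $\W_\infty(\tilde f)<6\pi$, and Proposition~\ref{prop:rigid} applies.
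\end{proof}

\section{Planar ends and proof of the main result}\label{sec:main}

\subsection{Cutting along a planar end}

\begin{lemma}\label{lem:end}
Let $\hat f\colon\hat\Sigma\to\R^3$ be regular at infinity, with $\hat\Sigma$ noncompact and $\partial\hat\Sigma$ compact or empty. Then $\theta^2(\hat f,\infty)$ is a positive integer. If it equals one, then $\hat\Sigma$ is a compact surface with one interior point removed. In this case, for large $R$, the part of $R^{-1}\hat f$ in $B_4\setminus B_{1/2}$ is a single graph over a plane through $0$, with $C^2$-norm tending to zero as $R\to\infty$.
\end{lemma}
\begin{proof}
Let $R_i\to\infty$. By the area and curvature bounds, a subsequence of $R_i^{-1}\hat f$ converges smoothly on compact subsets of $\R^3\setminus\{0\}$ to a union of planes with integer multiplicities. The union is nonempty, since $|\hat f|$ takes all large values. Its area in $B_R$ equals $\pi\theta^2(\hat f,\infty)R^2$ for every $R$. Hence all planes contain $0$, and their total multiplicity is $\theta^2(\hat f,\infty)$. If this is one, the graph property follows, since the sequence was arbitrary. Then all large values of $|\hat f|$ are regular and their level sets are circles.
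\end{proof}

\begin{lemma}\label{lem:cut}
Let $f_j\colon\Sigma\to\R^3$ satisfy the boundary conditions in \eqref{eq:flow}, with $\W(f_j)\to E$. Suppose that translated and rescaled copies of $f_j$ converge in the pointed sense to $\hat f$ as in Lemma~\ref{lem:end}, with $\theta^2(\hat f,\infty)=1$. Let $k$ be the genus of $\hat\Sigma$.
\begin{enumerate}
\item[(i)] If $\partial\hat\Sigma=\emptyset$, then $\beta_k\le\W(\hat f)+4\pi$ and $m_{g-k}\le E-\W(\hat f)$.
\item[(ii)] If $\phi_j(\partial\hat\Sigma)=\partial\Sigma$ for large $j$, then $m_k\le\W(\hat f)+4\pi$ and $\beta_{g-k}\le E-\W(\hat f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\sigma>0$ be small. Choose $R$ so large that the graph in Lemma~\ref{lem:end} has $C^2$-norm below $\sigma$, and that $\hat f$ has energy below $\sigma$ outside $B_{R/2}$. For large $j$, a suitable similar copy of $f_j$ then contains the graph of a function $u_j$ over $\{1\le|x|\le2\}\subset\R^2$ with $\|u_j\|_{C^2}\le2\sigma$.

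The middle circle of this annulus is the entire relative boundary of the image under $\phi_j$ of a compact connected subsurface of $\hat\Sigma$ of genus $k$. It therefore cuts $\Sigma$ into a connected inner piece of genus $k$ and a connected outer piece of genus $g-k$. For large $j$, their energies are $\W(\hat f)+O(\sigma)$ and $E-\W(\hat f)+O(\sigma)$.

Multiplying $u_j$ by fixed cutoff functions, we make each piece flat near the cut at a cost of $O(\sigma^2)$. We close the outer piece with a flat disk. We continue the inner piece outwards as a plane, and bend this plane into a round sphere of large radius, which adds at most $4\pi+\sigma$. Now undo the similarity. In case (i), the inner surface is closed and the outer one has the boundary data $(\Gamma,\N)$. In case (ii) it is the other way around. Let $\sigma\to0$.
\end{proof}

\begin{lemma}\label{lem:limit}
In the situation of Theorem~\ref{thm:BS}(II), suppose that the limit $\hat f$ of $(f(t_j),p)$ is noncompact and that $E=\lim_{t\to\infty}\W(f(t))<8\pi$. Then $4\pi\le\W_\infty(\hat f)\le E$ and $\theta^2(\hat f,\infty)=1$. Moreover, $\phi_j(\partial\hat\Sigma)=\partial\Sigma$ for large $j$, and $\hat f(\partial\hat\Sigma)=\Gamma$.
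\end{lemma}
\begin{proof}
Let $x_0\notin\hat f(\hat\Sigma)\cup\Gamma$. The integrand of $\mathcal J$ is nonnegative and converges locally uniformly. Thus \eqref{eq:mono} gives
\[
\W_\infty(\hat f)+2\B_{\hat f}(x_0)=\mathcal J(\hat f,x_0)\le\liminf_{j\to\infty}\mathcal J(f(t_j),x_0)\le E+2\B(x_0).
\]
Both boundary terms tend to zero as $|x_0|\to\infty$, so $\W_\infty(\hat f)\le E$. Lemma~\ref{lem:end} gives $\theta^2(\hat f,\infty)=1$, and hence $\W_\infty(\hat f)\ge4\pi$.

Suppose that, along a subsequence, the intrinsic distance in $f(t_j)$ from $p$ to some $p'\in\partial\Sigma$ tends to infinity. A further subsequence of $(f(t_j),p')$ converges to a second noncompact limit $\hat f'$. Compact subsets of the two limits correspond to disjoint subsets of $\Sigma$ for large $j$. The same argument then gives $8\pi\le\W_\infty(\hat f)+\W_\infty(\hat f')\le E$, a contradiction. So $\partial\Sigma$ stays at bounded intrinsic distance from $p$, and the remaining claims follow from the definition of pointed convergence.
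\end{proof}

\subsection{Proof of the main result and optimality in positive genus}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If the flow is stationary, then (b) holds. Otherwise we restart it at a later time and may assume that $\W(f_0)<\Lambda_g$. Put $E=\lim_{t\nearrow T}\W(f(t))$.

Suppose that the curvature is unbounded, and let $\hat f$ be the nonflat blow-up from Theorem~\ref{thm:BS}(I). If it has a boundary, then \eqref{eq:jump} gives
\[
\W_\infty(\hat f)\le\W(f_0)+2\sup_\Gamma\B\le\W(f_0)+2\sup_{\R^3}\B-2\pi<6\pi,
\]
which contradicts Proposition~\ref{prop:rigid}. If it has no boundary, then it is noncompact with $\W_\infty(\hat f)<8\pi$. Its genus $k$ is then positive by Theorem~\ref{thm:BS}(I), and $\theta^2(\hat f,\infty)=1$ by Lemma~\ref{lem:end}. Lemma~\ref{lem:cut}(i) yields
\[
m_{g-k}+\beta_k-4\pi\le E<\Lambda_g,
\]
contradicting \eqref{eq:Lambda}. Hence the curvature is bounded and $T=\infty$.

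Let $\hat f$ be a limit from Theorem~\ref{thm:BS}(II). If it is compact, then (b) holds and (a) does not. Otherwise (b) fails. Since $\B\to0$ at infinity, we have $E<\Lambda_g\le8\pi$, so Lemma~\ref{lem:limit} applies. If $k$ is the genus of $\hat\Sigma$, Lemma~\ref{lem:cut}(ii) gives $m_k+\beta_{g-k}-4\pi\le E<\Lambda_g$. By \eqref{eq:Lambda} this forces $k=g$, and then $4\pi=\beta_0\le E-\W(\hat f)$. Finally, $\hat\Sigma$ has one end, and the same genus and number of boundary components as $\Sigma$. This proves (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}(ii)]
Completing a competitor by the exterior of the unit disk and a large sphere shows that $m_h\ge\beta_h-4\pi$. Conversely, invert a closed minimizer of genus $h$ at one of its points, scale it down, and cut it off to the plane inside the unit disk. This gives surfaces which are flat near $\Gamma$ and have energy arbitrarily close to $\beta_h-4\pi$. Thus $m_h=\beta_h-4\pi$, as in \cite{Poz}. Together with \eqref{eq:beta} and \eqref{eq:circle}, this proves $\Lambda_g=\beta_g-4\pi<4\pi$ and provides the initial data.

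Let $\W(f_0)<4\pi$ and suppose that the curvature stays bounded. Then Theorem~\ref{thm:BS}(II) applies, and the limit is compact by Lemma~\ref{lem:limit}. It is a Willmore immersion of genus $g\ge1$ with energy below $4\pi$, contradicting Corollary~\ref{cor:circle}.
\end{proof}

\section{Finite-time singularities}\label{sec:finite}

\subsection{The force transmitted by a neck}

We consider surfaces of revolution about the $z$-axis which are symmetric under $z\mapsto-z$. By uniqueness of smooth solutions, the flow preserves these symmetries, cf.\ \cite{DMSS,Sch24}. Such a surface is described by a \emph{half profile} $(r,z)\colon[0,L]\to(0,\infty)\times\R$ with
\[
r'=\cos\vartheta,\qquad z'=\sin\vartheta,\qquad z(0)=0,\qquad\vartheta(0)=\tfrac\pi2,
\]
which extends smoothly with $r$ even and $z$ odd. The principal curvatures are $\vartheta'$ and $\sin\vartheta/r$. Set
\[
H=\vartheta'+\frac{\sin\vartheta}r,\qquad D=\vartheta'-\frac{\sin\vartheta}r,\qquad V=\frac1r(rH')'+\frac12D^2H,
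\]
\[
w^2=\int_0^LH^2r\dd s,\qquad\delta^2=\int_0^LV^2r\dd s.
\]
For the whole surface, $\W=\pi w^2$, $\|\nabla\W\|_{L^2}^2=\pi\delta^2$ and $\Area=4\pi\int_0^Lr\dd s$. By symmetry, $H'(0)=0$. Direct computations give
\begin{equation}\label{eq:basic}
(re^{i\vartheta})'=1+irHe^{i\vartheta},\qquad(r^2D)'=r^2H',
\end{equation}
\begin{equation}\label{eq:GB}
\int_0^L\Big(\vartheta'^2r+\frac{\sin^2\vartheta}r\Big)\dd s=w^2+2\cos\vartheta(L),\qquad\int_0^LD^2r\dd s=w^2+4\cos\vartheta(L).
\end{equation}
Write $r_0=r(0)$, $H_0=H(0)$ and $\rho(s)=\sqrt{s^2+r_0^2}$. Then $|z|\le\rho$, $\sqrt{r^2+z^2}\le\sqrt2\rho$ and $\int_0^sr\le\rho^2$. Integrating the first identity in \eqref{eq:basic}, we get
\begin{equation}\label{eq:cone}
\big|re^{i\vartheta}-(s+ir_0)\big|\le\rho(s)\Big(\int_0^sH^2r\Big)^{1/2}.
\end{equation}

The invariance of $\W$ under vertical translations and dilations leads to the quantities
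\[
\Phi=rH'\cos\vartheta+\frac r2DH\sin\vartheta,\qquad\Psi=r^2H'\sin\vartheta-\frac{r^2}2DH\cos\vartheta.
\]
For $V=0$ they correspond to the first integrals of hyperbolic elasticae in \cite{LS}. Using $\vartheta'=\frac12(H+D)$ and \eqref{eq:basic}, one finds $\Phi'=rV\cos\vartheta$ and $\Psi'=(r^2V+\Phi)\sin\vartheta$. Hence
\[
(\Psi-z\Phi)'=rV(rz'-zr').
\]
We have $\Psi(0)=0$, and the \emph{force} at the waist is
\begin{equation}\label{eq:F}
F:=\Phi(0)=-H_0\Big(1-\frac{r_0H_0}2\Big).
\end{equation}
By Cauchy--Schwarz, $|\Phi-F|\le\delta\rho$ and $|\Psi-z\Phi|\le\sqrt2\delta\rho^2$. Solving the definitions of $\Phi$ and $\Psi$ for $H'$ and $DH$, we obtain
\begin{equation}\label{eq:first}
\big|r^2H'-F(rr'+zz')\big|\le4\delta\rho^2,\qquad\Big|\frac{r^2}2DH-F(rz'-zr')\Big|\le4\delta\rho^2.
\end{equation}

\begin{lemma}\label{lem:neck}
For each $c>0$ there are $\tau,C>0$ with the following property. Suppose that $\frac12\le L\le2$, $w\le3$, $\delta\le1$, $r_0\le\tau$, and $r\ge c\rho$ on $[0,L]$. Put $\lambda=\log(1/r_0)$. Then $|H_0|\le2|F|$ and $|F|\le C/\lambda$, and there is a function $\ell$ on $[0,L]$ with
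\[
|H-F\ell|\le C\delta\qquad\text{and}\qquad|\ell-\log(r/r_0)|\le C\sqrt\lambda.
\]
\end{lemma}
\begin{proof}
Divide the first estimate in \eqref{eq:first} by $r^2$ and integrate. This gives
\[
|H-H_0-F\ell_0|\le C\delta,\qquad\text{where}\quad\ell_0(s)=\log\frac{r(s)}{r_0}+\int_0^s\frac{zz'}{r^2}.
\]
Since $|z|\le r/c$, \eqref{eq:GB} bounds the last integral by
\[
\frac1c\Big(\int_0^L\frac{\sin^2\vartheta}r\Big)^{1/2}\Big(\int_0^L\frac1r\Big)^{1/2}\le C\sqrt\lambda.
\]
As $w\le3$, there are $s_1\in[L/2,L]$ and $s_2\in[\sqrt{r_0},2\sqrt{r_0}]$ with $|H(s_1)|\le C$ and $|H(s_2)|\le C/\sqrt{r_0}$. At these points, $\ell_0(s_1)=\lambda+O(\sqrt\lambda)$ and $\ell_0(s_2)=\lambda/2+O(\sqrt\lambda)$. Taking the difference gives $\lambda|F|\le C/\sqrt{r_0}$ for small $\tau$, and then $|H_0|\le C/\sqrt{r_0}$.

In particular, $r_0|H_0|\le1$ for small $\tau$. By \eqref{eq:F}, $H_0=\kappa F$ with $|\kappa|\le2$. Set $\ell=\ell_0+\kappa$. Evaluating at $s_1$ once more gives $|F|\le C/\lambda$.
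\end{proof}

\subsection{Clamped annuli}

For $a\in(0,1)$, let $\Gamma$ consist of the two coaxial unit circles at heights $\pm a$, and let $\N$ be horizontal and point away from the axis. We consider half profiles with
\begin{equation}\label{eq:ends}
r(L)=1,\qquad z(L)=-a,\qquad e^{i\vartheta(L)}=1.
\end{equation}
They leave the waist upwards but end on the lower circle, so the two sheets of the annulus cross.

\begin{proposition}\label{prop:annulus}
There is a universal $w_0>0$ such that, for each $a\in(0,1)$, the number $\delta$ has a positive lower bound among all half profiles satisfying \eqref{eq:ends} and $w\le w_0$.
\end{proposition}
\begin{proof}
We may assume that $\delta\le1$. For $w_0\le\frac14$, \eqref{eq:cone} gives $\frac34\rho\le r\le\frac54\rho$. At $s=L$ it gives $r_0\le\frac43w$ and $\frac12\le L\le2$. So Lemma~\ref{lem:neck} applies with universal constants if $w_0$ is small, and $\lambda$ is as large as we wish.

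At $s=L$ we have $D=H$, and the second estimate in \eqref{eq:first} reads $|\frac12H(L)^2-aF|\le C\delta$. Hence
\begin{equation}\label{eq:sign}
F\ge-C\delta/a.
\end{equation}
Next, we integrate $(r\sin\vartheta)'=Hrr'$ over $[0,L]$ and integrate by parts. This gives
\[
0=2r_0+H(L)-r_0^2H_0-\int_0^Lr^2H'\dd s.
\]
By Lemma~\ref{lem:neck} and \eqref{eq:first}, the last two terms are $O(|F|+\delta)$, and $H(L)=F(\lambda+O(\sqrt\lambda))+O(\delta)$. For small $w_0$ we conclude that
\begin{equation}\label{eq:balance}
|2r_0+\lambda_*F|\le C\delta\quad\text{for some $\lambda_*\in[\lambda/2,2\lambda]$}.
\end{equation}
Together, \eqref{eq:sign} and \eqref{eq:balance} yield
\begin{equation}\label{eq:r0}
r_0/\lambda\le C\delta/a.
\end{equation}
Moreover, \eqref{eq:balance} and Lemma~\ref{lem:neck} give $\sup|H|\le C(r_0+\delta)$. Since $r|\sin\vartheta|\le r_0+\rho^2\sup|H|$, it follows that
\begin{equation}\label{eq:height}
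a\le\int_0^L|\sin\vartheta|\dd s\le C(r_0\lambda+\delta).
\end{equation}
If $\delta\to0$ along a sequence of profiles with $a$ fixed, then $r_0\to0$ by \eqref{eq:r0}. The right-hand side of \eqref{eq:height} then tends to zero, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:opt}(i)]
By \eqref{eq:circle} for each of the two circles, $\sup\B\le4\pi$, so $\Lambda_0\ge0$. Fix a smooth function $\chi$ with $\chi(r)=1$ for $r\le\frac14$ and $\chi(r)=0$ for $r\ge\frac12$. Let $f_0$ have the half profile
\[
z=a\,\chi(r)\operatorname{arcosh}(r/a)-a\,(1-\chi(r)),\qquad a\le r\le1.
\]
It is a catenoid for $r\le\frac14$ and flat for $r\ge\frac12$, so $\W(f_0)=O(a^2\log^2a)$. Choose $a$ so small that $\W(f_0)<\min\{\varepsilon,\pi w_0^2\}$.

Along the flow, the tangent at the waist stays vertical by symmetry, and it keeps pointing upwards by continuity. Thus Proposition~\ref{prop:annulus} applies at all times. It gives $\frac{\mathrm d}{\mathrm dt}\W(f)\le-c$ for some $c>0$, and so $T\le\W(f_0)/c$.
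\end{proof}

\subsection{Closed tori}

For a torus as in Theorem~\ref{thm:closed}, the two halves of the profile curve turn by the same angle, which must be zero. After a reflection, its half profile therefore satisfies
\begin{equation}\label{eq:eight}
z(0)=z(L)=0,\qquad\vartheta(0)=\vartheta(L)=\tfrac\pi2.
\end{equation}
The two ends can be interchanged by passing to $(r,-z)(L-s)$.

\begin{proposition}\label{prop:torus}
For each $E<9\pi$ there is $c>0$ such that all these tori with $\W(f)\le E$ satisfy
\[
\Area(f)\,\|\nabla\W(f)\|_{L^2}\ge c.
\]
\end{proposition}
\begin{proof}
The inequality is scale invariant, so let $L=1$. The real part of \eqref{eq:basic} gives $1\le w^2\int_0^1r$, which bounds the area from below. The imaginary part, integrated up to a zero of $\sin\vartheta$, gives $r_0\le3\sqrt{r_0+1}$, so $r\le11$. It remains to exclude a sequence of half profiles with $w_j^2\le9-\varepsilon$ and $\delta_j\to0$, where $\varepsilon\in(0,1)$ is fixed. We pass to subsequences without comment.

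\emph{Step 1: The limit curve.} The curves converge uniformly to some $(r,z)$. By \eqref{eq:GB}, the functions $\cos\vartheta_j$ have bounded variation. They converge pointwise to a function of bounded variation, which equals $r'$ almost everywhere. Hence $\sin^2\vartheta_j/r_j\to\infty$ almost everywhere on $\{r=0\}$, and this set is null by \eqref{eq:GB} and Fatou's lemma.

Locally in $\{r>0\}$, the tangents $e^{i\vartheta_j}$ converge uniformly and weakly in $W^{1,2}$. The limit has unit speed there, with $\int H^2r\le9-\varepsilon$ and $\int\sin^2\vartheta/r<\infty$. We call the components of $\{r>0\}$ \emph{arcs}. If an arc ends on the axis, then $\int1/r$ diverges there while $\cos\vartheta$ has a limit. So the arc meets the axis orthogonally.

\emph{Step 2: The limit meets the axis at most at one endpoint.} For $h\in\R$ set
\[
\sigma=r^2+(z-h)^2,\qquad q=(z-h)r'-rz',\qquad b=\frac{r\,(rr'+(z-h)z')}\sigma.
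\]
Then $b'=r(Hq/\sigma+2q^2/\sigma^2)\ge-H^2r/8$, which is the monotonicity formula in this setting. Where an arc leaves the axis at height $h$, we have $b\to1$. Where it arrives at the axis at height $h$, we have $b\to-1$. At other points of the axis, $b\to0$. At $s\in\{0,1\}$, if $r>0$, then $b=-rh/(r^2+h^2)\in[-\frac12,\frac12]$. Hence the integral of $H^2r$ over an arc is
\begin{itemize}
\item at least $8$ if both ends lie on the axis, and at least $16$ if they have the same height;
\item at least $4$ if it runs from $(r(0),0)$, $r(0)>0$, to $(0,h)$, and at least $8$ if $h\le0$;
\item at least $4$ if it runs from $(0,h)$ to $(r(1),0)$, $r(1)>0$, and at least $8$ if $h\ge0$.
\end{itemize}
Suppose that $r$ has a zero in $(0,1)$. Since the total is below $9$, there are exactly two arcs, each contributing less than $5$. They meet at one point $(0,h)$, where both $h>0$ and $h<0$ would have to hold. So $r>0$ on $(0,1)$, and the first item excludes $r(0)=r(1)=0$. Interchanging the ends if necessary, we may assume that $r>0$ on $(0,1]$.

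\emph{Step 3: The limit equations.} The functions $r_j^2D_jH_j$ are bounded in $L^1$ by \eqref{eq:GB}, and $r_jz_j'-z_jr_j'$ is bounded below by a positive constant near $s=1$. By \eqref{eq:first}, the forces $F_j$ are bounded, so we may assume that $F_j\to F$. Again by \eqref{eq:first}, $H_j$ converges locally uniformly in $\{r>0\}$, and there
\begin{equation}\label{eq:limit}
r^2H'=F(rr'+zz'),\qquad r^2DH=2F(rz'-zr').
\end{equation}
In particular the limit is smooth in $\{r>0\}$.

We claim that $F\ne0$. Otherwise $H$ is constant and $DH=0$. The constant is nonzero: this follows from Step~2 if $r(0)=0$, and from $1\le w^2\int r$ if $r(0)>0$. So $D=0$, and the curve lies on a circle centered on the axis. Since the tangent at $(r(1),0)$ is vertical, the center is the origin. But a regular arc of this circle in $\{r\ge0\}$ cannot start and end at $z=0$.

\emph{Step 4: The case $r(0)=0$.} By Step~2, $\int_0^1H^2r\ge8$. By lower semicontinuity there is $s_*>0$ with $\int_0^{s_*}H_j^2r_j\le1-\varepsilon/2$ for large $j$. Then \eqref{eq:cone} gives $r_j\ge c\rho_j$ on $[0,s_*]$ for some $c>0$. On $[s_*,1]$ such a bound holds by uniform convergence. As $r_j(0)\to0$, Lemma~\ref{lem:neck} yields $F_j\to0$, contradicting Step~3.

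\emph{Step 5: The case $r(0)>0$.} Now \eqref{eq:eight} passes to the limit. Reflection gives a closed curve $\zeta=r+iz$ in the right half-plane which has turning number zero and satisfies \eqref{eq:limit}. Such a free hyperbolic elastica does not exist \cite{LS,MuS}; we include a short proof.

By \eqref{eq:basic} and \eqref{eq:limit}, there is $\nu\in\R$ with $r^2D=\frac F2(|\zeta|^2-\nu)$. Consequently $(|\zeta|^2-\nu)H=4(rz'-zr')$, and
\[
\operatorname{Im}\big(\zeta'\,\overline{(\zeta^2+\nu)}\big)=2r(rz'-zr')-(|\zeta|^2-\nu)z'=(|\zeta|^2-\nu)\frac{rD}2=\frac{F(|\zeta|^2-\nu)^2}{4r}.
\]
This function does not change sign and does not vanish identically. Also, $\zeta^2+\nu\ne0$ along the curve: for $\nu\ge0$ because $r>0$, and for $\nu<0$ because the right-hand side has no zero. Hence
\[
\operatorname{Im}\oint\frac{\mathrm d\zeta}{\zeta^2+\nu}\ne0.
\]
For $\nu\ge0$ this contradicts Cauchy's theorem. For $\nu<0$, the quotient $\zeta'/(\zeta^2+\nu)$ is never real. The winding number of $\zeta$ about the only pole $\sqrt{-\nu}$ in the right half-plane therefore equals the turning number, which is zero. This contradicts the residue theorem.
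\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
The flow preserves the symmetries and the turning number, so Proposition~\ref{prop:torus} applies at all times with $E=\W(f_0)$. Therefore
\[
\Big|\frac{\mathrm d}{\mathrm dt}\Area(f)\Big|\le2\sqrt E\,\|\nabla\W(f)\|_{L^2}\le\frac{2\sqrt E}c\Area(f)\,\|\nabla\W(f)\|_{L^2}^2.
\]
Since $\int_0^T\|\nabla\W(f)\|^2_{L^2}\dd t\le E$, this gives $\Area(f(t))\le C\Area(f_0)$ with $C=C(E)$. Applying the proposition again, we get
\[
\frac{\mathrm d}{\mathrm dt}\W(f)\le-\frac{c^2}{C^2\Area(f_0)^2},
\]
and so $T<\infty$.

To construct initial data, take the curve $z=a\chi(r)\operatorname{arcosh}(r/a)$, $a\le r\le1$, with $\chi$ as above. Continue it by its image under $\zeta\mapsto1/\zeta$, traversed backwards. The two pieces are flat where they meet, and they turn by $-\frac\pi2$ and $\frac\pi2$. They thus form a smooth half profile satisfying \eqref{eq:eight}. On the first piece, $\int D^2r\to4$ as $a\to0$ by \eqref{eq:GB}. The second piece contributes the same amount, by the conformal invariance of $\int|A^0|^2\dd\mu$. Hence $w^2\to8$ by \eqref{eq:GB}, that is, $\W\to8\pi$.
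\end{proof}

\appendix
\section{Monotonicity formula and limits of the flow}\label{app}

Let $f$ be a smooth proper immersion with finite energy and quadratic area growth. Let $x_0\in\R^3$ be such that the integral
\[
\B_f(x_0)=\int_{\partial\Sigma}\frac{\langle\partial_\eta f,f-x_0\rangle}{|f-x_0|^2}\dd s
\]
converges absolutely. The density $\theta^2(f,x_0)$ counts interior preimages of $x_0$ with weight $1$ and boundary preimages with weight $\frac12$. Simon's monotonicity formula \cite{Sim,NP}, in the form of \cite[Proposition~C.1]{BS}, states that $\theta^2(f,\infty)=\lim_{R\to\infty}\mu(f^{-1}(B_R))/(\pi R^2)$ exists and that
\begin{equation}\label{eq:mono}
4\pi\theta^2(f,x_0)+\mathcal J(f,x_0)=\W_\infty(f)+2\B_f(x_0),\qquad
\mathcal J(f,x_0)=\frac14\int\Big(H+\frac{4\langle f-x_0,n\rangle}{|f-x_0|^2}\Big)^2\dd\mu.
\end{equation}
By \cite[Lemma~C.3]{BS}, $\B(q-d\,\N(q))\to\B(q)+\pi$ as $d\searrow0$ for each $q\in\Gamma$. In particular,
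\begin{equation}\label{eq:jump}
\sup_\Gamma\B\le\sup_{\R^3}\B-\pi.
\end{equation}

Following \cite[Definition~A.4]{BS}, we say that $(f_j,p_j)$ converges to $(\hat f,\hat p)$ \emph{in the pointed sense} if the following holds. There are diffeomorphisms $\phi_j$ from the members of an exhaustion of $\hat\Sigma$ onto relatively open subsets of $\Sigma$, respecting the boundaries, such that $f_j\circ\phi_j\to\hat f$ locally smoothly and $\phi_j^{-1}(p_j)\to\hat p$. Moreover, each intrinsic ball of fixed radius about $p_j$ lies in the image of $\phi_j$ for large $j$.

\begin{theorem}[Blatt--Schlierf \cite{BS}]\label{thm:BS}
Let $f$ be a maximal solution of \eqref{eq:flow}, of any genus. If the curvature is bounded on $[0,T)$, then $T=\infty$.
\begin{enumerate}
\item[(I)] If the curvature is unbounded, then translated and rescaled copies of $f(t_j)$, for some $t_j\nearrow T$, converge in the pointed sense to a nonflat Willmore immersion $\hat f\colon\hat\Sigma\to\R^3$ which is regular at infinity. One of the following holds.
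\begin{itemize}
\item $\hat\Sigma$ is noncompact without boundary, and $\W_\infty(\hat f)\le\W(f_0)+2\sup_{\R^3}\B$. If $\hat\Sigma$ has genus zero, then $\W_\infty(\hat f)\ge8\pi$.
\item Up to an isometry, $\hat f$ has the boundary data of Proposition~\ref{prop:rigid}, and $\W_\infty(\hat f)\le\W(f_0)+2\sup_\Gamma\B$.
\end{itemize}
\item[(II)] If the curvature is bounded, there are $t_j\nearrow\infty$ such that, for each $p\in\partial\Sigma$, every subsequence of $(f(t_j),p)$ has a further subsequence which converges in the pointed sense. Each limit is a Willmore immersion with bounded curvature which is regular at infinity, and its boundary is embedded into $\Gamma$ with conormal $\N$. If a limit is compact, then it is defined on $\Sigma$ and Theorem~\ref{thm:main}(b) holds. Conversely, if (b) holds, then all pointed limits are compact.
\end{enumerate}
\end{theorem}

This collects Theorem~4.1, Remark~4.2, Corollary~4.10 and parts of the proof of Theorem~1.1 in \cite{BS}. The bound in genus zero rests on \cite{KS04,Bry}. The decay at infinity follows from finite total curvature and the $\varepsilon$-regularity estimates \cite[Theorem~3.5]{KS01} and \cite[Proposition~4.4]{BS}, as in the proof of \cite[Proposition~4.7]{BS}. We use Theorem~\ref{thm:BS} as quoted; the compactness, uniqueness and \L ojasiewicz--Simon statements behind it are given in \cite{BS} with sketches of proof. Section~\ref{sec:finite} does not depend on Theorem~\ref{thm:BS}.

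\begin{thebibliography}{99}\small
\bibitem{Aro} N.~Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957).
\bibitem{BK} M.~Bauer, E.~Kuwert, Existence of minimizing Willmore surfaces of prescribed genus, \emph{Int. Math. Res. Not.} (2003).
\bibitem{Bla09} S.~Blatt, A singular example for the Willmore flow, \emph{Analysis} 29 (2009).
\bibitem{Bla18} S.~Blatt, A note on singularities in finite time for the constrained Willmore flow, arXiv:1807.02025.
\bibitem{BS} S.~Blatt, M.~Schlierf, A new localization approach for Willmore flows: Asymptotic analysis for the Dirichlet problem, arXiv:2610.26602.
\bibitem{Bry} R.~Bryant, A duality theorem for Willmore surfaces, \emph{J. Differential Geom.} 20 (1984).
\bibitem{Dal} A.~Dall'Acqua, Uniqueness for the homogeneous Dirichlet Willmore boundary value problem, \emph{Ann. Global Anal. Geom.} 42 (2012).
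\bibitem{DMSS} A.~Dall'Acqua, M.~M\"uller, R.~Sch\"atzle, A.~Spener, The Willmore flow of tori of revolution, arXiv:2005.13500.
\bibitem{Eic} S.~Eichmann, Improved long time existence for the Willmore flow of surfaces of revolution with Dirichlet data, arXiv:2402.05580.
\bibitem{Kus} R.~Kusner, Comparison surfaces for the Willmore problem, \emph{Pacific J. Math.} 138 (1989).
\bibitem{KS01} E.~Kuwert, R.~Sch\"atzle, The Willmore flow with small initial energy, \emph{J. Differential Geom.} 57 (2001).
\bibitem{KS04} E.~Kuwert, R.~Sch\"atzle, Removability of point singularities of Willmore surfaces, \emph{Ann. of Math.} 160 (2004).
\bibitem{LS} J.~Langer, D.~Singer, The total squared curvature of closed curves, \emph{J. Differential Geom.} 20 (1984).
\bibitem{LY} P.~Li, S.-T.~Yau, A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces, \emph{Invent. Math.} 69 (1982).
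\bibitem{MBS} E.~M\"ader-Baumdicker, J.~Seidel, The Willmore energy landscape of spheres and avoidable singularities of the Willmore flow, arXiv:2506.23359.
\bibitem{MM} N.~Marque, D.~Martino, Some global properties of umbilic points of Willmore immersions in the $3$-sphere, arXiv:2506.10720.
\bibitem{MN} F.~C.~Marques, A.~Neves, Min-max theory and the Willmore conjecture, \emph{Ann. of Math.} 179 (2014).
\bibitem{MS} U.~Mayer, G.~Simonett, A numerical scheme for axisymmetric solutions of curvature-driven free boundary problems, with applications to the Willmore flow, \emph{Interfaces Free Bound.} 4 (2002).
\bibitem{MW} J.~McCoy, G.~Wheeler, Finite time singularities for the locally constrained Willmore flow of surfaces, arXiv:1201.4541.
\bibitem{MuS} M.~M\"uller, A.~Spener, On the convergence of the elastic flow in the hyperbolic plane, arXiv:1901.03157.
\bibitem{NP} M.~Novaga, M.~Pozzetta, Connected surfaces with boundary minimizing the Willmore energy, \emph{Math. Eng.} 2 (2020).
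\bibitem{Pal} B.~Palmer, Uniqueness theorems for Willmore surfaces with fixed and free boundaries, \emph{Indiana Univ. Math. J.} 49 (2000).
\bibitem{Poz} M.~Pozzetta, On the Plateau--Douglas problem for the Willmore energy of surfaces with planar boundary curves, arXiv:1810.07662.
\bibitem{Sch10} R.~Sch\"atzle, The Willmore boundary problem, \emph{Calc. Var. Partial Differential Equations} 37 (2010).
\bibitem{Sch24} M.~Schlierf, On the convergence of the Willmore flow with Dirichlet boundary conditions, arXiv:2303.05374.
\bibitem{Sch25} M.~Schlierf, Global existence for the Willmore flow with boundary via Simon's Li--Yau inequality, arXiv:2402.07755.
\bibitem{Sim} L.~Simon, Existence of surfaces minimizing the Willmore functional, \emph{Comm. Anal. Geom.} 1 (1993).
\end{thebibliography}
\end{document}
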